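# The probability that three random permutations invariably generate the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eberhard, Ford and Green proved that three uniformly random permutations invariably generate $S_n$ with probability $o(1)$. We show that this probability has exact order $n^{-\gamma}(\log n)^{-3/2}$, where $\gamma=0.0022176\ldots$ is an explicit constant.

## 1. Introduction

Permutations $\pi_1,\dots,\pi_r$ *invariably generate* $S_n$ if every choice of conjugates of them generates $S_n$. This is impossible if they all fix sets of a common size $\ell$ with $0<\ell<n$.

### Previous results

Łuczak and Pyber [10] showed that boundedly many random permutations invariably generate $S_n$ with probability bounded away from zero. Pemantle, Peres and Rivin [12] showed that four suffice (see also [4]). Eberhard, Ford and Green [4] showed that three succeed with probability $o(1)$. They state no rate. Their proof makes about $\log\log n$ independent trials and so yields $O((\log n)^{-c})$.

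I know of no power saving in the literature. Integer analogues were studied by Maier and Tenenbaum [11], Stef [15], and Raouj and Stef [13]. Stef's bound for the exceptional set in the Maier–Tenenbaum theorem corresponds, for permutations, to a rate $\exp(-c\sqrt{\log n})$.

Brito, Fowler, Junge and Levy [1] and Burnette [2] extended the qualitative results to Ewens measures. Burnette also obtains sharp rates involving *two* permutations, using an exchange identity. He points out that the exchange argument breaks down for three.

### New results

Put
$$\nu_*=\frac2{\log2}=2.88539\ldots,\qquad \lambda=\log_2\frac3{\nu_*}=0.056196\ldots,$$
$$\gamma=3-\nu_*-2\lambda=3-\frac{2}{\log 2}\Big(1+\log\frac{3\log 2}{2}\Big)=0.0022176\ldots.$$
Let $\pi_1,\pi_2,\pi_3$ be independent uniform elements of $S_n$.

**Theorem 1.** *For all sufficiently large $n$,*
$$\mathbb P(\pi_1,\pi_2,\pi_3\text{ invariably generate }S_n)\asymp n^{-\gamma}(\log n)^{-3/2}.$$

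**Theorem 2.** *Let $p(n,k)$ be the probability that there is no $\ell\in[1,k]$ such that each $\pi_i$ fixes a set of size $\ell$. Uniformly for $2\le k\le n/2$,*
$$p(n,k)\asymp k^{-\gamma}(\log k)^{-3/2}.$$

The case $k=\lfloor n/2\rfloor$ gives the probability of invariably generating a transitive group.

Question 1 of [1] asks what happens at the critical Ewens parameters. Burnette [2] settled the first critical parameter, and we settle the second.

**Corollary 3.** *Let $\theta=2/(3\log 2)$. Take three independent multisets, each containing a Poisson$(\theta/a)$ number of copies of $a$, independently for each $a\ge1$. Almost surely they have a common positive subset sum.*

By [2, Theorem A and Table 1], the number of Ewens$(\theta)$ permutations needed for invariable generation in large degree is $3$ or $4$. It equals the least number of these multisets having, with positive probability, no common positive subset sum. So it is $4$.

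### Method

We reveal cycle lengths one at a time. With $N$ lengths available at scale $e^t$, there are $2^N$ selections and about $e^{2t}$ possible pairs of differences between the three totals. This leads to the random walk $W=N\log2-2t$. Keeping $W$ bounded above has probability of order $n^{-\gamma}(\log n)^{-3/2}$.

Allowing $W$ to reach height $M$ gains a factor of about $e^{\lambda M}$. The main task is to show that avoiding a common sum then costs a factor $e^{-\kappa M}$ with $\kappa>\lambda$. An unspecified $\kappa>0$ would not suffice, which is why explicit constants appear. Terminating decimals below are exact, and all computations can be checked by hand.

Combining a second moment with newly added parts is an idea from [11] and [4]. The random walk barrier comes from Ford [6]; see also [3, 7].

## 2. An exploration process

Let $v_1,v_2,v_3$ be the cube roots of unity, and let $\Lambda\subset\mathbb C$ be the lattice they span. For real $x_i$, we have $\sum x_iv_i=0$ if and only if $x_1=x_2=x_3$.

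Fix a sufficiently large constant $K_0$. For $t\ge0$ put
$$K=K_t=K_0e^t,\qquad m=m_t=\lfloor K\rfloor-1 .$$
The *marks* at time $t$ are the $3m$ vectors $av_i$ with $1\le a\le m$. We call $i$ the *colour* and $a$ the *size* of the mark.

Arrivals occur at times $t_1<t_2<\cdots$ with predictable intensity $\nu=\nu_t$. The $j$th arrival carries a mark $\xi_j$, chosen uniformly given the past. Write $\mathbb P_3$ and $\mathbb P_*$ for the laws with constant intensities $3$ and $\nu_*$. Let $N_t$ count the arrivals up to time $t$, and set
$$W_t=N_t\log2-2t,\qquad M_t=\max_{0\le s\le t}W_s .$$
Let $A_t$ be the event that no nonempty subfamily of $\xi_1,\dots,\xi_{N_t}$ has sum zero.

**Proposition 4.** *Let $\kappa=0.057$, and suppose that $2.8853\le\nu_t\le2.8855$ at all times. Then*
$$\mathbb E\big[1_{A_T}e^{\kappa M_T}\big]\ll1\qquad(T\ge0),$$
*with a constant depending only on $K_0$.*

## 3. Proof of Proposition 4

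As $K_0$ is large, we may assume
$$2.885\le\nu\le \nu K/m\le2.886 .$$

For a process $F$, write $\dot F$ for its derivative between arrivals and $F^+$ for its value if an arrival occurs now. Write $\langle\cdot\rangle$ for the average over the mark of that arrival, and put
$$\mathcal LF=\dot F+\nu\langle F^+-F\rangle .$$
If $F$ is piecewise absolutely continuous and has no upward jumps except at arrivals, the compensation formula gives
$$\mathbb EF_T\le F_0+\mathbb E\int_0^T\mathcal LF\,dt. \tag{1}$$
All processes below are bounded on $[0,T]$ by $C_T^{1+N_T}$ for some constant $C_T$, so all expectations are finite.

Define
$$\Sigma_t=1+\int_0^te^{W_s}\,ds,\qquad U=e^W/\Sigma,\qquad V=\sqrt U .$$
Then
$$\dot\Sigma=U\Sigma,\quad \dot U=-2U-U^2,\quad U^+=2U,\quad \dot V=-V(1+V^2/2),\quad V^+=\sqrt2\,V .$$

Let $\mu=\mu_t$ be the distribution of $-\sum_{j\in J}\xi_j$, where $J$ is a uniform subset of $\{1,\dots,N_t\}$. Let $S\subset\Lambda$ be its support. An arrival with mark $\xi$ gives
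$$\mu^+(x)=\tfrac12\big(\mu(x)+\mu(x+\xi)\big),\qquad S^+=S\cup(S-\xi).$$

### Step 1. A large support creates zero sums

Call a mark a *trap* if it lies in $S$. An arrival whose mark is a trap creates a zero sum. Let $K\ell$ be the number of traps, so that $0\le\ell\le3$, and put
$$\Pi_t=1_{A_t}e^{-0.24\ell}.$$
Then $\dot\Pi=0.24\ell\,\Pi$. All jumps of $\Pi$ are downward, including those caused by an increase of $m$.

Let $H$ be the set of sums of two marks of different colours. Each point of $H$ determines its two marks. Call a point of $S\cap H$ *free* if neither of its marks is a trap. Let $K^2u=|S\cap H|$, and let $K^2u_{\rm f}$ be the number of free points. Each trap is involved in $2m$ points of $H$, so
$$u\le u_{\rm f}+2\ell .$$

For a mark $\xi$ that is not a trap, let $KF(\xi)$ be the number of free points involving $\xi$. Then $F(\xi)\le2$ and $\sum_\xi F(\xi)=2Ku_{\rm f}$. If $\xi$ arrives, the other mark of each such point becomes a new trap. By convexity, $1-e^{-0.24F}\ge0.19F$ for $0\le F\le2$. Also $\nu/(3m)\ge0.96/K$. Hence
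$$\nu\langle\Pi-\Pi^+\rangle\ge0.96(\ell+0.38u_{\rm f})\Pi .$$
It follows that
$$\mathcal L\Pi\le-0.36\,u\,\Pi,\qquad \nu\langle\Pi-\Pi^+\rangle\ge4\dot\Pi. \tag{2}$$

Fix $T$ and define
$$I(f)=\mathbb E\int_0^T\Pi\,\Sigma^\kappa f\,dt,\qquad \mathcal Af=\mathcal Lf+0.06\,Uf .$$
Call $f\ge0$ *admissible* if it is smooth between arrivals and $f^+\ge f/4$ for every mark. For such $f$, (2) gives
$$\mathcal L(\Pi f)=\Pi\mathcal Lf+\dot\Pi f-\nu\langle(\Pi-\Pi^+)f^+\rangle\le\Pi\mathcal Lf .$$
Since $\kappa\le0.06$, applying (1) to $\Pi\Sigma^\kappa f$ yields
$$0\le\mathbb E[\Pi_T\Sigma_T^\kappa f_T]\le f_0+I(\mathcal Af). \tag{3}$$
For example, $\mathcal AU\le0.886U-0.94U^2$, so
$$I(U^2)\le I(U)+O(1). \tag{4}$$
Here and below, $O(1)$ depends only on $K_0$.

The process $2\Sigma+e^W=\Sigma(2+U)$ is nondecreasing and is at least $e^W$. Thus $e^{\kappa M_T}\le\Sigma_T^\kappa(2+U_T)$. Taking $f=2+U$ in (3), we obtain
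$$\mathbb E[1_{A_T}e^{\kappa M_T}]\ll1+I(U).$$
It therefore remains to prove that $I(U)=O(1)$.

### Step 2. A smooth weight

We replace the cutoff to $H$ by a wider smooth weight. This is possible because points outside $H$ enter it as $K$ grows. Put
$$s_x=\frac{4|x|^2}{9K^2},\qquad y=\frac1{K^2}\sum_{x\in S}(1-s_x)_+^2,\qquad R=\frac1{K^2}\sum_{x\in S}g(s_x),$$
where
$$g(s)=\begin{cases}s/2-s^2/6,&0\le s\le1/3,\\ (1-s)_+^3/(6s),&s\ge1/3.\end{cases}$$
The function $g$ is continuous and satisfies
$$0\le g(s)\le\tfrac13(1-s)_+^2,\qquad 2(sg(s))'=1_{s\le1/3}-(1-s)_+^2\quad(s\ne\tfrac13).$$

Every $x\in\Lambda$ can be written as $av_i+bv_j$ with $i\ne j$ and integers $a,b\ge0$. Then $|x|^2=a^2-ab+b^2\ge\frac34\max(a,b)^2$. So all but $O(K)$ of the lattice points with $s_x\le1/3$ lie in $H$. Consequently
$$-\dot R\le u-y+O(1/K).$$
Also $R^+\ge R$. By (2), the process $\Phi=\Pi\Sigma^\kappa e^{-0.36R}$ therefore satisfies
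$$\mathcal L\Phi\le\big(\kappa U-0.36y+O(1/K)\big)\Phi .$$
We have $\mathbb Ee^{W_t}\le e^t$, so $\mathbb E\Sigma_t^\kappa\le e^{\kappa t}$ and $I(1/K)=O(1)$. Thus (1) gives
$$0.36\,I(ye^{-0.36R})\le\kappa I(U)+O(1). \tag{5}$$

Now define
$$X=K^2\sum_x\mu(x)^2,\qquad Q=K^{-2}\sum_x|x|^2\mu(x),\qquad G=\sum_x(1-s_x)_+\,\mu(x).$$
Then $1-\frac49Q\le G\le1$, and $G^2\le yX$ by Cauchy–Schwarz.

Summing over all of $\Lambda$ shows that $y\le\sqrt3\pi/2+O(1/K)\le3$. As $R\le y/3$, we have $e^{0.36R}\le e^{0.12y}\le1+0.15y$. Hence $G^2e^{0.36R}\le y(X+0.15)$, and
$$ye^{-0.36R}\ge\frac{G^2}{X+0.15}\ge\frac25UG-\frac{U^2}{25}(X+0.15).$$
Insert this in (5). Using (4) and $5\kappa/0.36<0.792$, we get
$$1.178\,I(U)\le\tfrac89I(UQ)+\tfrac15I(U^2X)+O(1). \tag{6}$$
We shall bound the right side by $1.172\,I(U)+O(1)$.

### Step 3. Second moments

Put
$$Y=\frac K3\sum_{i=1}^3\ \sum_{L\in\Lambda/\mathbb Zv_i}\mu(L)^2 .$$
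Between arrivals, $\dot X=2X$, $\dot Y=Y$ and $\dot Q=-2Q$. An arrival multiplies each of $X,Y,Q$ by at least $1/2$. Moreover
$$\langle X^+\rangle\le\frac X2+\frac{K}{4m}Y,\qquad \langle Y^+\rangle\le\frac23Y+\frac K{6m},\qquad \langle Q^+\rangle\le Q+\frac16 . \tag{7}$$

To see this, note that any finitely supported $p\ge0$ on $\mathbb Z$ satisfies
$$\frac1m\sum_{a=1}^m\sum_x\Big(\frac{p(x)+p(x+a)}2\Big)^2\le\frac12\sum_xp(x)^2+\frac1{4m}\Big(\sum_xp(x)\Big)^2 .$$
Applying this on each line parallel to the new mark gives the first bound in (7). For the second, apply it to the projection of $\mu$ to $\Lambda/\mathbb Zv_i\cong\mathbb Z$ when the new colour is not $i$. When the new colour is $i$, that projection is unchanged. The third bound holds because $\langle\xi\rangle=0$ and $\langle|\xi|^2\rangle\le K^2/3$.

From (7), $\mathcal A(UX)\le-0.94U^2X+1.443UY$. So (3) gives
$$0.94\,I(U^2X)\le1.443\,I(UY)+O(1). \tag{8}$$

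### Step 4. Three test functions

Write $h=1/(1+1.4V)$, so that $1/(1+\sqrt2V)\le h$.

**(a)** Let $\eta(V)=V^2/(1+V)$. It is increasing, so $\eta Q$ is admissible, and $\eta(\sqrt2V)\le2Uh$. By (7) and $\nu\le2.89$,
$$\mathcal A(\eta Q)\le-B_1UQ+0.962\,Uh,$$
where
$$B_1=\frac{(1+V^2/2)(2+V)}{(1+V)^2}+\frac{4.89-0.06V^2}{1+V}-5.78h .$$
Expansion shows that $(1+V)^2(1+1.4V)(B_1-1.08)$ equals
$$0.03+V(0.304-0.8V+0.7V^2)+V^2(0.102-0.456V+0.616V^2).$$
Both quadratics have negative discriminant, so $B_1\ge1.08$. By (3),
$$1.08\,I(UQ)\le0.962\,I(Uh)+O(1). \tag{9}$$

**(b)** Let $\phi(V)=0.37V+5V^2/(1+V)^2$. It is increasing, so $\phi Y$ is admissible. By (7),
$$\mathcal A(\phi Y)\le-\Big[V(1+\tfrac{V^2}2)\phi'(V)+(1.885-0.06V^2)\phi(V)-1.924\,\phi(\sqrt2V)\Big]Y+0.481\,\phi(\sqrt2V).$$
Since $\phi(\sqrt2V)\le0.37\sqrt2V+10Uh^2$, the bracket is at least $B_2U$, where
$$B_2=\frac{0.06}V+0.16V+5\Big(\frac{2+V^2}{(1+V)^3}+\frac{1.885-0.06V^2}{(1+V)^2}-3.848h^2\Big).$$
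Expansion shows that $V(1+V)^3(1+1.4V)^2(B_2-1)$ equals
$$0.06-0.467V+1.2566V^2-0.0722V^3-0.5286V^4+2.2544V^5-1.1592V^6+0.3136V^7 .$$
Coefficient by coefficient, this is at least
$$\begin{aligned}&(0.06-0.47V+V^2)+V^2(0.25-0.33V+0.47V^2)\\&\quad+V^3(0.25-V+1.05V^2)+V^5(1.2-1.16V+0.31V^2).\end{aligned}$$
All four quadratics have negative discriminant, so $B_2\ge1$. By (3),
$$I(UY)\le0.481\,I(0.37\sqrt2V+10Uh^2)+O(1). \tag{10}$$

Combining (6), (8), (9) and (10), and rounding coefficients up, we find
$$1.178\,I(U)\le I(0.08V+0.8Uh+1.5Uh^2)+O(1). \tag{11}$$

**(c)** Let
$$\zeta(V)=0.2+\frac{1.3-0.6V}{1+V^2/2}=\frac{r(V)}{1+V^2/2},\qquad r(V)=1.5-0.6V+0.1V^2 .$$
The quadratics $r(V)$ and $r(\sqrt2V)-r(V)/2$ have negative discriminant and are positive. Hence $\zeta$ is admissible. Direct computation gives
$$\dot\zeta+0.06U\zeta=0.012V^2+\frac{V(0.6+1.378V-0.336V^2)}{1+V^2/2},$$
$$\zeta^+-\zeta=\frac{V\big(-0.6(\sqrt2-1)-0.65V+0.3(2-\sqrt2)V^2\big)}{(1+V^2/2)(1+V^2)} .$$
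Since $2.885\le\nu\le2.886$, it follows that $\mathcal A\zeta\le B_3$, where
$$B_3=0.012V^2+\frac{V(-0.117-0.497V+0.772V^2+1.378V^3-0.336V^4)}{(1+V^2/2)(1+V^2)} .$$

We claim that
$$B_3\le1.172U-0.08V-0.8Uh-1.5Uh^2. \tag{12}$$
The right side minus the left side, multiplied by $(1+1.4V)^2(1+V^2/2)(1+V^2)/V$, equals
$$\begin{aligned}&0.037-0.5394V+2.70012V^2-2.33788V^3\\&\quad-2.11872V^4+0.96832V^5+1.64416V^6+1.1368V^7 .\end{aligned}$$
Coefficient by coefficient, this is at least
$$\begin{aligned}&0.0324-0.547065V+2.64586V^2-2.46388V^3-2.19392V^4+0.9544V^5+1.56V^6+V^7\\&\qquad=(V^2-0.82V+0.09)^2\,(V^3+3.2V^2+5.35V+4),\end{aligned}$$
which is nonnegative. This proves (12).

By (3) and (12), the right side of (11) is at most $1.172\,I(U)+O(1)$. As $I(U)$ is finite, we conclude that $I(U)=O(1)$. This proves Proposition 4. ∎

## 4. The probability of no zero sum

**Proposition 5.** *For integers $T\ge1$, we have $\mathbb P_3(A_T)\asymp e^{-\gamma T}T^{-3/2}$.*

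Up to time $T$, the density of $\mathbb P_3$ with respect to $\mathbb P_*$ is
$$(3/\nu_*)^{N_T}e^{-(3-\nu_*)T}=e^{-\gamma T}e^{\lambda W_T}.$$
So we must show that
$$\mathbb E_*[1_{A_T}e^{\lambda W_T}]\asymp T^{-3/2}. \tag{13}$$
Under $\mathbb P_*$, the sequence $W_0,W_1,W_2,\dots$ is a centred random walk.

**Lemma 6.** *For fixed $\varepsilon>0$,*
$$\beta_j(\varepsilon):=\mathbb E_*\exp\big(\varepsilon W_j-2\varepsilon\max(W_0,W_1,\dots,W_j)\big)\ll_\varepsilon(1+j)^{-3/2}.$$

*Proof.* Spitzer's identity [14] for the joint law of a random walk and its maximum gives
$$\sum_{j\ge0}\beta_j(\varepsilon)z^j=e^{f(z)},\qquad f(z)=\sum_{j\ge1}\frac{z^j}j\,\mathbb E_*e^{-\varepsilon|W_j|}.$$
The point masses of $N_j$ are $O(j^{-1/2})$. So the $j$th coefficient of $f$ is at most $Cj^{-3/2}$, and $f(1)<\infty$. In any composition of $j$ into $d$ parts, some part is at least $j/d$. Hence the $j$th coefficient of $f^d$ is at most $Cd\,(j/d)^{-3/2}f(1)^{d-1}$. Divide by $d!$ and sum over $d$. ∎

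### The upper bound in (13)

Let $\varepsilon=10^{-5}$ and $Z=\exp(\varepsilon W_T-2\varepsilon M_T)$. Let $\widetilde{\mathbb P}$ have density $Z/\mathbb E_*Z$ with respect to $\mathbb P_*$.

Since $Z$ depends only on the arrival times, the marks remain uniform under $\widetilde{\mathbb P}$. The intensity at time $t$ is $\nu_*$ times the ratio of the conditional expectations of $Z$, given the past, with and without an arrival at $t$.

Inserting an arrival raises $W_T$ by $\log2$ and raises $M_T$ by an amount in $[0,\log2]$. So it multiplies $Z$ by a factor in $[2^{-\varepsilon},2^\varepsilon]$. The new intensity therefore lies in $[2^{-\varepsilon}\nu_*,2^\varepsilon\nu_*]$, and Proposition 4 applies to $\widetilde{\mathbb P}$.

As $W_T\le M_T$ and $\lambda+\varepsilon<\kappa$, we have $e^{\lambda W_T}\le Ze^{\kappa M_T}$. Thus
$$\mathbb E_*[1_{A_T}e^{\lambda W_T}]\le\mathbb E_*Z\cdot\widetilde{\mathbb E}[1_{A_T}e^{\kappa M_T}]\ll\beta_T(\varepsilon)\ll T^{-3/2}.$$

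### The lower bound in (13)

In this part, implied constants do not depend on $K_0$. Let
$$E=\{W_1,W_2,\dots,W_T\le0,\ W_T\ge-1\}.$$
Suppose $-1\le W_T\le0$. Cyclically shifting the $T$ increments to start at a maximum of the walk produces a path in $E$. By Stirling's formula,
$$\mathbb P_*(E)\ge T^{-1}\,\mathbb P_*(-1\le W_T\le0)\gg T^{-3/2}. \tag{14}$$

Split the walk at an integer $s$, and consider the functional of Lemma 6 with $\varepsilon=1/2$ on each piece. On $E$, it equals $e^{W_s/2}$ for the first piece and is at least $e^{(W_s-1)/2}$ for the second. The two pieces are independent, so
$$\sum_{s=1}^T\mathbb E_*[1_Ee^{W_s}]\ll\sum_{s=1}^T\beta_s(\tfrac12)\beta_{T-s}(\tfrac12)\ll T^{-3/2}. \tag{15}$$

Now condition on the arrival times. Suppose a nonempty set $J$ of indices has zero sum. Let $j=\max J$, and let $i$ be the largest index in $J$ whose colour differs from that of $j$.

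Given the colours, there are at most $2^{i-1+d}$ candidate sets $J$ for each pair $(i,j)$. Here $d$ counts the indices strictly between $i$ and $j$ that have the colour of $j$. The mean of $2^d$ is $(4/3)^{j-i-1}$. Each candidate has zero sum with probability at most $1/(m_{t_i}m_{t_j})$, because the other sizes determine those of $\xi_i$ and $\xi_j$.

Put $\rho_j=2^{j/2}e^{-t_j}$ and $\alpha=4/(3\sqrt2)<1$. The conditional probability that $A_T$ fails is
$$\ll K_0^{-2}\sum_{i<j\le N_T}\alpha^{j-i}\rho_i\rho_j\ll K_0^{-2}\sum_{j\le N_T}\rho_j^2\ll K_0^{-2}\sum_{s=1}^Te^{W_s}.$$
The last step sums a geometric series over the arrivals in each interval $(s-1,s]$.

By (15), $\mathbb P_*(E\setminus A_T)\ll K_0^{-2}T^{-3/2}$. For large $K_0$, (14) then gives $\mathbb P_*(E\cap A_T)\gg T^{-3/2}$. Since $W_T\ge-1$ on $E$, this proves (13) and Proposition 5. ∎

## 5. Proofs of the main results

### The Poisson model

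At constant intensity $3\theta$, the numbers of arrivals with the various marks $av_i$ are independent Poisson variables. We have $m_t=j$ for a length of time at most $\log\frac{j+2}{j+1}\le\frac1{j+1}$. So the mean number of arrivals with mark $av_i$, over all time, is at most
$$\theta\sum_{j\ge a}\frac1{j(j+1)}=\frac\theta a .$$
The arrivals can therefore be realised inside three independent multisets with Poisson$(\theta/a)$ multiplicities.

*Proof of Corollary 3.* Here $3\theta=\nu_*$, so $M_T\to\infty$ almost surely. Proposition 4 and Fatou's lemma give $\mathbb P_*(\bigcap_TA_T)=0$. A nonempty zero sum of marks is a common positive subset sum. ∎

From now on $\theta=1$. Let $q(k)$ be the probability that the three multisets, restricted to parts at most $k$, have no common positive subset sum.

For large $k$, take $T=\lfloor\log(k/K_0)\rfloor$. The parts revealed by time $T$ are at most $k$. The remaining parts up to $k$ form an independent Poisson process of total mean $3\sum_{a\le k}1/a-3T=O(1)$, which is empty with probability $\gg1$. Hence $q(k)\asymp\mathbb P_3(A_T)$, and Proposition 5 gives
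$$q(k)\asymp k^{-\gamma}(\log 2k)^{-3/2}\qquad(k\ge1). \tag{16}$$

We use Harris's inequality [8], which says that decreasing events in independent variables are positively correlated. For a finite multiset $\mathbf c$ with $c_a$ copies of $a$, write
$$|\mathbf c|=\sum_a ac_a,\qquad w(\mathbf c)=\prod_a\frac1{a^{c_a}c_a!}.$$
By Cauchy's formula, $w(\mathbf c)$ is the probability of cycle type $\mathbf c$ in $S_{|\mathbf c|}$.

### Upper bounds in Theorems 1 and 2

Delete from a uniform permutation the cycle containing the point $1$. The remaining cycle type equals a given $\mathbf c$ with $|\mathbf c|<n$ with probability $w(\mathbf c)/n$. This is at most $e$ times the probability that a Poisson multiset, restricted to parts at most $n$, equals $\mathbf c$. Therefore
$$p(n,k)\le e^3\,\mathbb P(D),$$
where $D$ is the event that the three Poisson multisets have no common subset sum in $[1,k]$.

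Let $D'$ be the event that the parts of the first multiset of size at most $k/2$ have total at most $k$. Markov's inequality gives $\mathbb P(D')\ge1/2$. Both events are decreasing, so
$$\tfrac12\mathbb P(D)\le\mathbb P(D\cap D')\le q(k/2).$$
With (16), this proves the upper bound in Theorem 2. Taking $k=\lfloor n/2\rfloor$ gives the upper bound in Theorem 1.

### Lower bound in Theorem 1

Let $\mathcal G_k$ be the set of triples $(\mathbf c_1,\mathbf c_2,\mathbf c_3)$ with parts at most $k$, with no common positive subset sum, and with $\sum_i|\mathbf c_i|\le6k$. By the inequalities of Markov and Harris, $\mathcal G_k$ has Poisson probability at least $q(k)/2$. Thus
$$\sum_{\mathcal G_k}w(\mathbf c_1)w(\mathbf c_2)w(\mathbf c_3)\gg k^3q(k). \tag{17}$$

Take $k=\lfloor n/25\rfloor$, so that $|\mathbf c_i|<n/4$. Complete each triple in $\mathcal G_k$ to cycle types in $S_n$ as follows.

- Add one long cycle to each of $\mathbf c_2$ and $\mathbf c_3$.
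- Add one long cycle to $\mathbf c_1$ if this gives an odd permutation. Otherwise add two cycles, the shorter having any length in $[n/4,n/3]$. This gives an odd permutation.

The completions of $\mathbf c_i$ have total probability $\gg w(\mathbf c_i)/n$.

The completed types have no common fixed-set size in $(0,n)$. Indeed, by complementation we may suppose such a size is at most $n/2$. It is then at most $|\mathbf c_2|<n/4$. So no added cycle is used in any of the three permutations, contrary to the definition of $\mathcal G_k$.

By (17), with probability $\gg q(k)$, the permutation $\pi_1$ is odd and every choice of conjugates of $\pi_1,\pi_2,\pi_3$ generates a transitive group. If one of these groups is not $S_n$, then each $\pi_i$ lies in a transitive subgroup other than $A_n$ and $S_n$.

By Eberhard, Ford and Koukoulopoulos [5, Theorem 1.1], the proportion of permutations lying in such a subgroup is $O(n^{-0.08})$. So the exceptional event has probability $O(n^{-0.24})=o(q(k))$. Together with (16), this proves Theorem 1. ∎

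### Lower bound in Theorem 2

If $k>n/25$ and $n$ is large, the bound follows from Theorem 1. For bounded $n$ it holds because $p(n,k)>0$.

Suppose $k\le n/25$. By [3, Proposition 2.1] (see also [9]), if $\mathbf c$ has parts at most $k$ and $n-|\mathbf c|>k$, then the cycles of length at most $k$ in a uniform permutation have type $\mathbf c$ with probability $\asymp w(\mathbf c)/k$. Summing over $\mathcal G_k$ and using (17) gives $p(n,k)\gg q(k)$. With (16), this proves Theorem 2. ∎
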